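\documentclass[11pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Oh}{{\rm O}}
\newcommand{\Os}{{\rm O}^{*}}
\newcommand{\Solve}{\operatorname{Solve}}
\newcommand{\dist}{\operatorname{dist}}

\title{Longest Common Subsequence and Edit Distance\\ in Near-Quadratic Time and Near-Square-Root Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes a longest common subsequence, or the exact edit distance with an optimal alignment, of two read-only strings of length $n$ in $n^{2+{\rm o}(1)}$ time and $n^{1/2+{\rm o}(1)}$ bits of working space. This halves the space exponent of Hirschberg's 1975 algorithm and keeps its time exponent, which is optimal under the Strong Exponential Time Hypothesis. The result holds for every alignment grid with polynomially bounded integer weights. The same method finds a longest increasing subsequence with $n^{1/3+{\rm o}(1)}$ bits in $n^{2+{\rm o}(1)}$ time, and in $n^{5/3+{\rm o}(1)}$ time for permutations. Both results rest on an almost-linear-time algorithm for shortest paths through a sequence of Monge matrices that stores only $n^{{\rm o}(1)}$ words per matrix.
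\end{abstract}

\section{Introduction}
The longest common subsequence (LCS) and the edit distance are the basic measures of similarity between strings. For strings of lengths $n_1,n_2\le n$, both are shortest-path problems in an \emph{alignment grid}. Its vertices are the integer points of $[0,n_1]\times[0,n_2]$, its weighted edges have directions $(1,0)$, $(0,1)$ and $(1,1)$, and the path runs from $(0,0)$ to $(n_1,n_2)$. For edit distance the weights are the costs of the edit operations. For LCS a diagonal edge has weight $-1$ when its two symbols match, and all other weights are zero. Dynamic programming takes $\Oh(n^2)$ time~\cite{WF74}, and Hirschberg~\cite{H75} showed that $\Oh(n)$ words suffice, even to output the path.

Either resource alone is fairly well understood. The Strong Exponential Time Hypothesis excludes time $\Oh(n^{2-\varepsilon})$ for every $\varepsilon>0$~\cite{ABW15,BI18,BK15}. Savitch's theorem~\cite{savitch} reduces the space to $\Oh(\log^2 n)$ bits, at the price of quasipolynomial time. We ask how much space is needed when the time is to remain essentially quadratic.

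Kiyomi, Horiyama, and Otachi~\cite{lcs} computed the LCS length in $\Oh(n^3)$ time with $n/2^{\Theta(\sqrt{\log n})}$ bits. They left open whether $\Oh(n^{1-\varepsilon})$ bits suffice in any polynomial time. Chmel et al.~\cite{chmel} recently matched their space bound with catalytic memory. Polynomial time and $\Oh(n^{\varepsilon})$ space have been achieved for approximating LCS and edit distance~\cite{cheng} and for reachability in layered planar graphs~\cite{CT}, but those algorithms do not compute exact distances.

For the longest increasing subsequence (LIS) problem, the corresponding threshold is $\sqrt n$. Kiyomi et al.~\cite{lisjournal} obtained $\Oh(n^2\log n/s)$ time with $\Oh(s)$ words for $\sqrt n\le s\le n$. Matsumoto and Kiyomi~\cite{MK}, whose paper is our starting point, obtained $\Oh(n^{2+\varepsilon})$ time with $\sqrt n/2^{\Theta(\sqrt{\log n})}$ bits. They also noted that the algorithm of~\cite{lcs} can be tuned to $\Oh(n^{2+\varepsilon})$ time, still with $n/2^{\Theta(\sqrt{\log n})}$ bits. They asked for a polynomial-factor saving in space for LIS, and pointed out that it would give one for LCS.

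\paragraph{Our results.}
We save a polynomial factor in space for both problems without raising the time exponent above two. The space exponent drops from $1$ to $1/2$ for LCS and edit distance, and from $1/2$ to $1/3$ for LIS. For permutations, our LIS algorithm has time--space product $n^{2+{\rm o}(1)}$, like that of~\cite{lisjournal}, but at a point far below the square-root threshold. Throughout, we write
\[
\Os(f)=f\cdot 2^{\Oh(\sqrt{\log n\log\log n})},
\]
so that the hidden factor is $n^{{\rm o}(1)}$.

\paragraph{Technical overview.}
We divide the grid along antidiagonals into about $\sqrt n$ strips. Distances across a strip form a Monge matrix, as in the parallel alignment algorithms of Apostolico et al.~\cite{AALM}. We can store a few values for every strip boundary, but no entire boundary. We therefore draw a small number of \emph{cuts} through all the strips, and solve the \emph{cells} between consecutive cuts recursively, from left to right.

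A useful cut has two properties. Shortest paths need to cross it only from left to right, and the information they carry across it varies by at most $\Oh(t)$ once one row of the matrix is subtracted. For such cuts, a few representative vertices per strip transmit the distances with total error below $t/2$ (Lemma~\ref{lem:cells}).

The main ingredient is a converse. From distances with error $t$, supplied as a stream, we construct balanced cuts with parameter $t$ for a sweep in the \emph{opposite} direction (Lemma~\ref{lem:turn}). The cuts follow a monotone map between consecutive boundaries, which records where the distances first drop by more than $t$ relative to a matrix row. An orbit of this map can be followed through all the strips in a single run of the stream. Alternating the two lemmas halves the error until it vanishes. Only polylogarithmically many sweeps are needed, however many cells there are, and this keeps the overhead of the recursion subpolynomial.

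Several other ingredients are borrowed. Halving the error in phases is the scaling paradigm of Gabow~\cite{gabow}. Keeping one representative per rounded value is familiar from approximate LIS algorithms~\cite{GJKK}, and our balancing step uses the sample merging of Munro and Paterson~\cite{MP80}. Chakraborty and Tewari~\cite{CT} use a planar sweep with a few marks per boundary for reachability. Restarting from a small stored set, and handing a subproblem a short artificial summary of what precedes it, parallel the small piles and artificial prefixes of~\cite{lisjournal,MK}.

\begin{theorem}[Main theorem]\label{thm:main}
The following tasks can be performed deterministically, with read-only input and write-only output.
\begin{enumerate}
\item[(a)] In an alignment grid with integer weights of absolute value $n^{\Oh(1)}$, a shortest path and its length can be output in $\Os(n^2)$ time using $\Os(\sqrt n)$ bits. In particular, this holds for LCS and for edit distance with polynomially bounded integer costs.
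\item[(b)] An LIS of a sequence of length $n$ can be output in $\Os(n^2)$ time using $\Os(n^{1/3})$ bits. For a permutation of $1,\ldots,n$, the time is $\Os(n^{5/3})$.
\end{enumerate}
\end{theorem}
The general result on Monge matrices is Theorem~\ref{thm:monge}. We derive part~(a) from it in Section~\ref{sec:grid}, and part~(b) in Section~\ref{sec:lis}.

\section{Model and notation}\label{sec:model}
We use a random-access machine with words of $\Theta(\log n)$ bits and count only its working memory. Symbols and keys are integers of $\Oh(\log n)$ bits, and the weight of a grid edge is computable in constant time. Logarithms are binary, $[N]=\{1,\ldots,N\}$, and $n$ is assumed to be sufficiently large.

\paragraph{Monge matrices and tiles.}
An $N\times N$ matrix $M$ is \emph{Monge} if
\begin{equation}\label{eq:monge}
x\longmapsto M(y,x)-M(y',x)\quad\text{is nondecreasing whenever }y\le y'.
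\end{equation}
Fix integer Monge matrices $M_1,\ldots,M_K$ with entries in $[-U,U]$, where $1\le K,N,U\le n^{\Oh(1)}$. We regard $M_i(y,x)$ as the length of an edge from column $y$ of \emph{layer} $i-1$ to column $x$ of layer $i$. These edges form \emph{step} $i$.

For a parameter $W\in[N]$, divide $[N]$ into \emph{tiles} of $W$ consecutive columns, the last possibly shorter. The matrices are accessed only through \emph{tile products}. Given a step $i$, an input tile $Y$, an output tile $X$, and a vector $f$ on $Y$ whose entries are $\Oh(\log n)$-bit integers or $+\infty$, a tile product returns
\[
\min_{y\in Y}\bigl(f(y)+M_i(y,x)\bigr)\qquad\text{for all }x\in X.
\]
One product suffices to read a matrix entry. By bisection, $\Oh(\log n)$ products find a minimizing $y$ for a given $x$.

\paragraph{Instances.}
An \emph{instance} consists of consecutive layers $a,\ldots,b$ with possibly empty vertex sets $V_i\subseteq[N]$. Each vertex is \emph{fixed} or \emph{free}. The \emph{top layer} $a$ has no free vertices, the free vertices of each layer form an interval of columns, and $V_{i-1}\ne\emptyset$ whenever layer $i$ has a free vertex. A fixed vertex $x\in V_i$ comes with a value $d_i(x)$. The value of a free vertex is
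\[
d_i(x)=\min_{y\in V_{i-1}}\bigl(d_{i-1}(y)+M_i(y,x)\bigr),
\]
and every minimizing $y$ is a \emph{predecessor} of $x$. The \emph{area} of an instance is its number of free vertices. When the step $i$ is understood, we put
\[
D_u(x)=d_i(x)-M_i(u,x)\qquad(u\in V_{i-1}).
\]

\paragraph{Streams.}
A \emph{rightward stream with error $t$} lists each vertex $x\in V_i$ of an instance once, together with an estimate $\varphi_i(x)$, subject to three conditions.
\begin{itemize}
\item[(S1)] The top layer comes first, and each layer is listed in increasing order. The other layers may be interleaved.
\item[(S2)] A fixed vertex has $\varphi_i(x)=d_i(x)$. A free vertex has $\varphi_i(x)=\varphi_{i-1}(y)+M_i(y,x)$ for some $y\in V_{i-1}$ listed before it.
\item[(S3)] Every vertex has $\varphi_i(x)\le d_i(x)+t$.
\end{itemize}
Condition (S2) implies $\varphi\ge d$. A stream with error zero is \emph{exact}. Streams are never stored. Each is generated by a deterministic procedure, so repeated \emph{runs} give the same list.

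Reversing the columns of all layers preserves~\eqref{eq:monge}. Hence every definition and lemma below has a mirror image, with \emph{leftward} and \emph{rightward} exchanged. Finally, set
\[
B=2^{\lceil\sqrt{\log n\log\log n}\rceil},\qquad L=\lceil\log K\rceil,
\]
and note that $\sqrt B\ge 2(L+1)$.

\section{The earlier limited-workspace algorithms}
We use two known algorithms on small pieces of the input.

\begin{theorem}[Hirschberg~\cite{H75}]\label{thm:hirschberg}
A shortest path in an alignment grid with sides at most $h$ can be output in order in $\Oh(h^2)$ time using $\Oh(h)$ words.
\end{theorem}
Hirschberg treats LCS, but his method applies unchanged to arbitrary weights. It finds a middle vertex of the path by a forward and a backward dynamic program, and recurses on both sides.

The \emph{rank} of a key in a sequence is the length of a longest increasing subsequence ending at that key.

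\begin{theorem}[Kiyomi et al.~{\cite[Sections 4 and 5]{lisjournal}}]\label{thm:piles}
Consider a sequence of $m$ keys with LIS length $\ell$, and let $s\ge\sqrt m$. With $\Oh(s)$ words one can
\begin{enumerate}
\item[(a)] report the rank of every key during $\Oh(1+\ell/s)$ left-to-right scans, spending $\Oh(\log(2m))$ time per key and scan;
\item[(b)] output a strictly increasing subsequence of length $\ell$ in $\Oh((m+m^2/s)\log^2(2m))$ time.
\end{enumerate}
\end{theorem}
Part~(a) describes their length algorithm. Each of its iterations takes two scans and identifies the rank of every key whose rank lies in a window of $2s$ values. It then terminates or advances the window by between $s$ and $2s$.

\paragraph{Where the linear space arises.}
Hirschberg's algorithm stores the distances to an entire line of the grid. The algorithm of~\cite{lcs} stores only one of $F$ parts of the middle line, and tries all parts. It must recurse to depth about $\log F$ before the grid is thin enough, so its overhead is $F^{\Theta(\log F)}$. This is superpolynomial when $F=n^{\varepsilon}$. In our recursion the subproblems of one sweep are disjoint, and the overhead per level is only polylogarithmic.

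\section{Combining cells across safe cuts}\label{sec:cells}
A \emph{cut} of an instance is a sequence $(u_a,\ldots,u_b)$ with $u_i\in V_i\cup\{0\}$. The vertices $x\le u_i$ of layer $i$ lie on its left. The cut is \emph{$t$-safe} if the following hold at every step $i$, where $u=u_{i-1}$ and $v=u_i$.
\begin{itemize}
\item[(C1)] Every free $x\le v$ has a predecessor $y\le u$.
\item[(C2)] If $u\ne0$, then $D_u(x')\le D_u(x)+2t$ for all free $x,x'$ with $v<x<x'$.
\end{itemize}
The \emph{empty cut}, with no vertex on its left, and the \emph{full cut}, with all vertices on its left, are always safe.

Consider $t$-safe cuts $u^0\le u^1\le\cdots\le u^B$, ordered componentwise, where $u^0$ is empty and $u^B$ is full. \emph{Cell} $c$ consists of the vertices on the left of $u^c$ but not of $u^{c-1}$. For an instance of area $A$, we call these cuts a \emph{rightward $t$-partition} if every cell has at most $\max(1,A/\sqrt B)$ free vertices.

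\begin{lemma}\label{lem:cells}
Let $t\ge1$ be an integer. Given a rightward $t$-partition, a rightward stream with error less than $t/2$ can be generated from $\Oh(\log n)$ runs of an exact rightward stream for each of $B$ instances. Instance $c$ consists of cell $c$ and at most $6B+1$ additional fixed vertices per layer.
\end{lemma}
\begin{proof}
\textit{Witnesses.} Put $\eta=\lceil t/(2B)\rceil$. Consider a cut and a step $i$, with $u$ and $v$ as above, and suppose that $\varphi$ has been defined on the left of the cut. If $u=0$, or if layer $i$ has no free vertex beyond $v$, this step has no witnesses. Otherwise let $w$ be the first free vertex beyond $v$. For $y\in V_{i-1}$ with $y\le u$, define
\[
g_y(x)=\varphi_{i-1}(y)+M_i(y,x)-M_i(u,x),
\qquad \gamma=\min_{y\le u}g_y(w).
\]
Each $g_y$ is nondecreasing by~\eqref{eq:monge}. The \emph{levels} are the multiples of $\eta$ in $[\gamma,\gamma+3t]$, and there are at most $6B+1$ of them. The \emph{reach} of $y$ at level $\theta$ is the largest free $x\ge w$ with $g_y(x)\le\theta$, if there is one. For each level, choose a vertex $y_\theta$ of maximum reach as its \emph{witness}. It exists because $\theta\ge\gamma$.

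\textit{The stream.} Process the cells in order. Instance $c$ consists of cell $c$ and the witnesses of cut $u^{c-1}$, the latter fixed at their values $\varphi$. This is a valid instance: by (C1), a free vertex of the cell has a predecessor in this cell or an earlier one, and in the second case the step has a witness. Define $\varphi$ on cell $c$ to be the exact values in instance $c$.

We list the top layer directly. Then, for each $c$, we pass on the vertices of cell $c$ below the top layer from one run of the exact stream of instance $c$. Witnesses have been listed earlier, so (S1) and (S2) hold. In particular, $\varphi\ge d$.

\textit{Error.} We prove by induction on the layer that $\varphi\le d+(c-1)(\eta-1)$ on cell $c$. This suffices, since $B(\eta-1)<t/2$. Let $x$ be a free vertex of cell $c$ in layer $i$. By (C1), it has a predecessor $y$ in a cell numbered at most $c$. If $y$ is in cell $c$, then $\varphi_i(x)\le\varphi_{i-1}(y)+M_i(y,x)$, and the bound is inherited.

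Otherwise use the notation above for cut $u^{c-1}$, so that $y\le u$ and $x\ge w$. We have $D_u(w)\le\gamma$ because $\varphi\ge d$. Induction and (C2) now give
\[
\gamma\le g_y(x)\le D_u(x)+(c-2)(\eta-1)\le\gamma+2t+(c-2)(\eta-1).
\]
Consequently the least multiple $\theta$ of $\eta$ with $\theta\ge g_y(x)$ is a level. Its witness has reach at least $x$, and so $g_{y_\theta}(x)\le\theta\le g_y(x)+\eta-1$. Therefore
\[
\varphi_i(x)\le\varphi_{i-1}(y)+M_i(y,x)+\eta-1\le d_i(x)+(c-1)(\eta-1).
\]

\textit{Finding the witnesses.} For every cut and step, maintain $\gamma$, the witnesses and their reaches with respect to the cells processed so far. When cell $c$ is processed, we update these data for all cuts $u^{c'}$ with $c'\ge c$.

The function $x\mapsto\min_y g_y(x)$, with $y$ ranging over layer $i-1$ of cell $c$, is nondecreasing. One run of the stream of instance $c$ evaluates it, with minimizers, at $\Oh(B)$ prescribed points for every cut and step simultaneously. Evaluating it at $w$ updates $\gamma$. Bisection over $\Oh(\log n)$ further runs finds the best reach in the cell at each level, which we compare with the stored one. No information is lost when $\gamma$ decreases. A new level lies below the old $\gamma$, so no earlier vertex has a reach there, and a discarded level never returns.
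\end{proof}

\section{Constructing safe cuts from a stream}\label{sec:turn}
In this section we fix a \emph{leftward} stream with error $t$ and construct a \emph{rightward} $t$-partition.

Consider a step $i$ and a vertex $u\in V_{i-1}$. Let $X(u)$ consist of the free vertices of layer $i$ listed after $u$, together with the last one listed before $u$, if there is one. Since the stream is leftward, $X(u)$ is an initial part of the free interval, and $X(u)\subseteq X(u')$ for $u<u'$. Put
\[
G_u(x)=\varphi_i(x)-M_i(u,x),\qquad\text{so that}\qquad D_u\le G_u\le D_u+t.
\]
Call $x\in X(u)$ a \emph{drop} for $u$ if $G_u(x)<G_u(x')-t$ for some $x'\in X(u)$ with $x'>x$. Let $q(u)$ be the largest drop, or $0$ if there is none, and put $q(0)=0$. Thus $q$ maps $V_{i-1}\cup\{0\}$ to $V_i\cup\{0\}$.

\begin{lemma}\label{lem:drop}
The map $q$ is nondecreasing. Moreover, for $u\in V_{i-1}$ and free vertices $x,x'$ of layer $i$:
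\begin{enumerate}
\item[(a)] if $x\le q(u)$, then every predecessor of $x$ is smaller than $u$;
\item[(b)] if $q(u)<x<x'$, then $D_u(x')\le D_u(x)+2t$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u<u'$, the function $G_{u'}-G_u$ is nondecreasing by~\eqref{eq:monge}, and $X(u)\subseteq X(u')$. Every drop for $u$ is therefore a drop for $u'$, which proves monotonicity.

For $y\in V_{i-1}$ with $y\ge u$, and free $z\le z'$, the definition of $d_i$ and~\eqref{eq:monge} give
\begin{equation}\label{eq:bound}
D_u(z')\le d_{i-1}(y)+M_i(y,z')-M_i(u,z')\le d_{i-1}(y)+M_i(y,z)-M_i(u,z).
\end{equation}

(a) Let $z=q(u)$. There is a free $z'>z$ with
\[
D_u(z)\le G_u(z)<G_u(z')-t\le D_u(z').
\]
If $z$ had a predecessor $y\ge u$, the right side of~\eqref{eq:bound} would equal $D_u(z)$, a contradiction. Now suppose that $x\le z$ has a predecessor $y\ge u$, and let $y_0<u$ be a predecessor of $z$. Since $y$ is at least as good as $y_0$ for $x$, it is at least as good for $z$ by~\eqref{eq:monge}. Then $y$ is a predecessor of $z$, which we have excluded.

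(b) The vertex $x$ is not a drop. If $x'\in X(u)$, it follows that
\[
D_u(x')\le G_u(x')\le G_u(x)+t\le D_u(x)+2t.
\]
Otherwise put $z=\max(x,\max X(u))$. Then $z<x'$, and $z$ was listed before $u$. Also $G_u(z)\le G_u(x)+t$, because either $z=x$ or both lie in $X(u)$. By (S2), $\varphi_i(z)=\varphi_{i-1}(y)+M_i(y,z)$ for some $y$ listed before $z$, and hence before $u$. Thus $y>u$, and~\eqref{eq:bound} gives $D_u(x')\le G_u(z)\le D_u(x)+2t$.
\end{proof}

\paragraph{Example.}
Let $M(y,x)=(x-y)^2$, and let the top layer be $\{1,3,5\}$ with all values zero. The free vertices $1,\ldots,5$ of the next layer have values $(0,1,0,1,0)$. Take $\varphi=d$ and $t=1$. Then $G_3=(-4,0,0,0,-4)$, so $q(3)=1$. Indeed, column $1$ has only the predecessor $1$, whereas column $2$ also has the predecessor $3$.

\medskip
The \emph{orbit} of a vertex $u$ is the sequence $u,q(u),q^2(u),\ldots$ in successive layers.

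\begin{lemma}\label{lem:trace}
One run of the stream computes the orbits of any given vertices down to given layers. If $\Oh(B)$ of these orbits traverse each step, this requires $\Oh(KB)$ words.
\end{lemma}
\begin{proof}
For each layer, remember the free vertex listed most recently and its estimate. When the current vertex $u$ of an orbit is listed, every member of $X(u)$ is either remembered or still to come, in decreasing order. Maintain the maximum of $G_u$ over the members seen so far. The first member that falls more than $t$ below this maximum is $q(u)$. It is recognized at the moment it is listed, so the same procedure can continue from it. If no such member appears, the rest of the orbit is zero.
\end{proof}

\begin{lemma}\label{lem:turn}
For an instance of area $A\ge1$, a rightward $t$-partition can be computed with $\Oh(\log^2n)$ runs of a leftward stream with error $t$ and $\Oh(KB)$ additional words.
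\end{lemma}
\begin{proof}
\textit{An order whose initial segments are safe.} Form a forest on the disjoint union of the sets $V_i\cup\{0\}$. The roots are in the last layer, and the parent of $u$ is $q(u)$. Order roots and siblings by column, and let $\prec$ be the preorder of this forest. Since $q$ is nondecreasing, the zeros come first and $\prec$ agrees with the column order on each layer. For $y$ in layer $i$ and $x$ in layer $j>i$, we have
\begin{equation}\label{eq:order}
x\prec y\quad\Longleftrightarrow\quad x\le q^{j-i}(y).
\end{equation}

For a free vertex $z$, the vertices up to and including $z$ form the left side of a cut. We claim that it is $t$-safe. Let $u,v$ be its entries at some step. Since $q(u)\prec u\preceq z$, we have $q(u)\le v$, and Lemma~\ref{lem:drop}(b) gives (C2). If the layer of $u$ has no larger vertex, (C1) is immediate. Otherwise let $u^+$ be the next vertex. Then $v\preceq z\prec u^+$, so $v\le q(u^+)$ by~\eqref{eq:order}, and Lemma~\ref{lem:drop}(a) gives (C1).

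\textit{Balancing.} To \emph{compress} a weighted multiset of total weight $A'>0$, sort it by $\prec$ and select the first elements at which the cumulative weight reaches $A'/B,2A'/B,\ldots,A'$. Give each selection weight $A'/B$. The weight of any initial segment does not increase, and it decreases by at most $A'/B$.

Build a binary tree of height at most $L$ over the layers below the top. At a leaf, compress the free vertices of the layer, with unit weights. This needs only arithmetic on an interval. At an inner node, compress the union of the samples of its children. Nodes without free vertices have empty samples. By~\eqref{eq:order}, sorting at a node requires only the orbits of at most $2B$ vertices within the layers of that node. Lemma~\ref{lem:trace} therefore handles all nodes of one depth in one run.

Let $z_1\preceq\cdots\preceq z_B$ be the sample at the root. It undercounts the free vertices of any initial segment by at most $(L+1)A/B$, and never overcounts them. Thus at most $(c+L)A/B$ free vertices strictly precede $z_c$, while at least $cA/B$ lie up to and including $z_c$. Take the cuts of $z_1,\ldots,z_{B-1}$, together with the empty and full cuts. No free vertex follows $z_B$, so every cell has at most
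\[
\lfloor(L+1)A/B\rfloor+1\le\max(1,A/\sqrt B)
\]
free vertices.

\textit{Computing the cuts.} Let $z$ be a sample vertex in layer $j$. From layer $j$ downward, its cut is its orbit. Put $e_j=z-1$. By~\eqref{eq:order}, the entry $e_i$ of the cut in a layer $i<j$ is the largest $y\in V_i\cup\{0\}$ with $q^{j-i}(y)\le e_j$. Monotonicity gives
\[
e_i=\max\{y\in V_i\cup\{0\}:q^{i'-i}(y)\le e_{i'}\}\qquad(i<i'\le j).
\]
For $k=L,L-1,\ldots,0$, consider all $i$ for which $j-i$ is an odd multiple of $2^k$. The value $e_{i+2^k}$ is already known, and we find $e_i$ from it by bisection on $y$. The orbits needed for different $i$ traverse disjoint sets of steps. By Lemma~\ref{lem:trace}, all these bisections, for all cuts, can proceed simultaneously. They take $\Oh((L+1)\log(2N))$ runs in total.
\end{proof}

\section{Recursive exact streams}\label{sec:rec}
We now describe a procedure $\Solve$ that generates an exact stream of an instance in a requested direction. Call a layer \emph{wide} if it has more than $W$ free vertices, and \emph{narrow} otherwise. The top layer is narrow. Split the instance into \emph{segments}, each consisting of a narrow layer and the maximal, possibly empty, run of wide layers after it.

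The segments are processed from top to bottom. When a segment is reached, the values of its narrow layer are in memory. Regarding them as fixed makes the segment an instance of its own. While its last layer is being listed with exact values, we accumulate the values of the next narrow layer by tile products and componentwise minima.

\paragraph{Base case.}
A segment without wide layers is listed from memory.

\paragraph{Recursive case.}
Otherwise let $t_0$ be the least power of two with $t_0\ge2U$. For a first rightward partition, order the vertices of the segment by layer and then by column. Divide this order into $B$ consecutive parts with at most $\lceil A/B\rceil\le\max(1,A/\sqrt B)$ free vertices each, where $A$ is the area of the segment. The resulting cuts satisfy (C1), since every vertex follows the entire previous layer. Values of free vertices in one layer differ by at most $2U$, so $D_u$ varies by at most $4U$ on them. Hence this is a $t_0$-partition. We refine it as follows.

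\begin{quote}\small
\textbf{Procedure} $\Solve(I,\text{direction})$\\
\hspace*{1em}\textbf{for each} segment of $I$, from top to bottom:\\
\hspace*{2em}\textbf{if} it has no wide layer, list it from memory;\\
\hspace*{2em}\textbf{else}:\\
\hspace*{3em}$\Pi\gets$ the initial $t_0$-partition.\\
\hspace*{3em}\textbf{for} $t=t_0,t_0/2,\ldots,2$:\\
\hspace*{4em}Let $S$ be the stream defined by $\Pi$ and Lemma~\ref{lem:cells}.\\
\hspace*{4em}$\Pi\gets$ the $(t/2)$-partition obtained from $S$ by Lemma~\ref{lem:turn}.\\
\hspace*{3em}List the stream defined by the $1$-partition $\Pi$ and Lemma~\ref{lem:cells}.\\
\hspace*{2em}During the listing, accumulate the values of the next narrow layer.
\end{quote}

The exact streams required by Lemma~\ref{lem:cells} are generated by recursive calls. Each iteration reverses the direction of $\Pi$, and we choose the initial direction so that the last one is as requested. The recursion terminates because the area decreases. The final stream of a segment has error below $1/2$, and is exact because all values are integers. The concatenation of these streams satisfies (S1)--(S3) for $I$, since each narrow layer is listed after the whole layer above it.

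\section{Complexity}
\begin{theorem}\label{thm:monge}
Let $M_1,\ldots,M_K$ and $W$ be as in Section~\ref{sec:model}. Given $x_0\in[N]$ and nonempty intervals $I_1,\ldots,I_K\subseteq[N]$, the values
\[
\min_{x_1\in I_1,\ldots,x_{K-1}\in I_{K-1}}\ \sum_{i=1}^K M_i(x_{i-1},x_i)\qquad(x_K\in I_K)
\]
can be listed deterministically in $\Os(KN)$ time using $\Os(K+W)$ words, apart from the cost of tile products. Each product for step $i$ can be charged to its input tile in layer $i-1$ or its output tile in layer $i$, so that every tile of every layer is charged $\Os(1)$ times.
\end{theorem}
\begin{proof}
Run $\Solve$ with $x_0$ fixed at value zero in layer $0$ and with free intervals $I_1,\ldots,I_K$. Every estimate is the length of a path from $x_0$, and so has $\Oh(\log n)$ bits.

\paragraph{Depth.}
An instance of area at most one has no wide layer. The recursion therefore has depth $r=\Oh(\log n/\log B)$. The calls made for one segment can be grouped into \emph{rounds}, each containing at most one call per cell of a single partition. There are $\Oh(\log n)$ values of $t$, and $\Oh(\log^2n)$ runs of $S$ for each. Every run calls each cell $\Oh(\log n)$ times. Thus a segment has at most $P=\Oh(\log^4n)$ rounds, and our choice of $B$ gives $P^r=\Os(1)$.

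\paragraph{Number of calls.}
Label each call by the sequence of round numbers leading to it from the root. There are at most $P^j$ labels at depth $j$. By induction on $j$, calls with the same label have disjoint sets of free vertices.

Fix a layer and a tile $T$ in it. If a call at depth $j+1$ has a free vertex in $T$, then in its parent this layer is wide and the free interval meets $T$. Such an interval contains an end of $T$. Hence there are at most two such parents per label, and at most $2P^j\cdot PB$ such calls. Summing over $j$, we obtain:
\begin{equation}\label{eq:calls}
\text{only $\Os(1)$ calls have a free vertex in a given tile of a given layer.}
\end{equation}

\paragraph{Space.}
The fixed vertices of a layer consist of at most $(6B+1)r$ witnesses and, in a top layer, an interval of at most $W$ columns. An instance thus occupies $\Os(K+W)$ words. A call additionally stores two narrow layers, two partitions, and the data of Lemmas~\ref{lem:cells}--\ref{lem:turn}, which take $\Oh(KB^2)$ words. It has only one active child at a time, whose stream is consumed as it is produced. Multiplying by the depth leaves $\Os(K+W)$ words.

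\paragraph{Tile products.}
Streams are passed on in \emph{batches}. When a narrow layer is listed from memory, each witness is a batch by itself, and the remaining interval gives one batch per tile. Batches are then forwarded or discarded by the ancestors. The stream of a call has $\Os(1)$ batches of fixed vertices per layer. Each of its batches of free vertices originates in a call where these vertices are free and their layer is narrow, and that call contributes one batch per tile. By~\eqref{eq:calls}, every stream has $\Os(1)$ batches per tile. Since a segment has at most $PB$ children, a call handles $\Os(1)$ batches per tile altogether.

Consider the products that one call performs for step $i$. A batch of layer $i-1$ causes $\Os(1)$ products with its tile as input, to evaluate the minima in Lemma~\ref{lem:cells} or to accumulate a narrow layer. A batch of free vertices of layer $i$ causes $\Oh(B)$ products with its tile as output, to evaluate the functions $G_u$ in Lemma~\ref{lem:trace}. There are $\Os(1)$ further products, which read $M_i(u,x)$ at the prescribed points of Lemma~\ref{lem:cells} and at the remembered vertices of Lemma~\ref{lem:trace}. In every case the output tile contains a free vertex of the call.

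If a product is caused by a batch whose tile contains a free vertex of the call, charge it to that tile. The fixed vertices occupy only $\Os(1)$ tiles, so $\Os(1)$ products of this step remain. Charge these to their output tiles. A call then charges only tiles in which it has free vertices, each $\Os(1)$ times. The asserted bound follows from~\eqref{eq:calls}.

\paragraph{Remaining time.}
A call spends $\Os(W)$ time per layer of its instance and per batch it handles. This amounts to $\Os(W)$ per layer and per tile containing one of its free vertices. By~\eqref{eq:calls}, there are $\Os(KN/W)$ pairs of a call and such a tile. A nonroot call has at least two layers, and all but its top layer are wide in its parent. The number of pairs of a call and one of its layers is therefore also $\Os(KN/W)$. The total time is $\Os(KN)$.
\end{proof}

\section{Outputting an optimal alignment}\label{sec:grid}
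\subsection{Recovering the crossing points}
\begin{lemma}\label{lem:path}
Given $x_0$ and $x_K$, columns $x_1,\ldots,x_{K-1}$ minimizing $\sum_iM_i(x_{i-1},x_i)$ can be computed within the bounds of Theorem~\ref{thm:monge}.
\end{lemma}
\begin{proof}
Compute the optimum. Restrict the middle layer to one half of its current interval, test whether the optimum changes, and keep a half that attains it. After $\Oh(\log n)$ tests, one column remains. Store it and recurse on the layers before and after it, as in~\cite{H75}. This recursion has depth $\Oh(\log n)$, and at each depth a layer belongs to at most two subproblems.
\end{proof}

\subsection{From the grid to Monge matrices}
Extend the alignment grid to $\mathbb Z^2$ by edges of weight zero. Subdivide every diagonal edge at its midpoint, and put its weight on the first half. We call the integer points \emph{corners} and the midpoints \emph{centers}. A vertex $(\alpha,\beta)$ has \emph{row} $\alpha+\beta$ and \emph{column} $\beta-\alpha$. Keep rows $0,\ldots,n_1+n_2$ and columns $-n,\ldots,n$, and identify these columns with $[N]$, where $N=2n+1$. The paths from $(0,0)$ to $(n_1,n_2)$ and their lengths are unchanged.

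Each pair of a row and a column is one vertex. An edge leads to the next row and changes the column by at most one. Every vertex before the last row has an edge that keeps its column. Only edges leaving corners change the column, and corners alternate with centers along a row. Consequently, two paths cannot exchange their column order without sharing a vertex.

Divide the graph into $K=\Oh(n/h)$ \emph{strips} of height at most $h$, for a parameter $h\le n$. Their boundary rows are the layers. Let $\dist_i(y,z)$ be the distance across strip $i$, which is $+\infty$ if $z$ is unreachable from $y$. Let $\omega\ge1$ be an integer bound on the absolute weights, put $\Lambda=4n\omega+1$, and define the finite matrix
\begin{equation}\label{eq:strip}
M_i(y,x)=\min_z\bigl(\dist_i(y,z)+\Lambda|x-z|\bigr).
\end{equation}
Thus a path may jump along a layer at a high price. A route from the first row to the last that uses a jump costs more than $2n\omega$, while every path costs at most $2n\omega$. So an optimal sequence of columns from $(0,0)$ to $(n_1,n_2)$ consists of the crossing points of a shortest path.

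\begin{lemma}
The matrices~\eqref{eq:strip} are Monge.
\end{lemma}
\begin{proof}
Let $y<y'$ and $x<x'$. We must show that $M_i(y,x)+M_i(y',x')\le M_i(y,x')+M_i(y',x)$. Let the two terms on the right be attained by paths from $y$ to $z$ and from $y'$ to $z'$. If $z\ge z'$, the paths share a vertex, and we exchange their tails together with the jumps. If $z<z'$, we exchange only the targets of the jumps, using $|x-z|+|x'-z'|\le|x'-z|+|x-z'|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $h=W=\lceil\sqrt n\rceil$. Paths that cross a strip from an input tile stay within $W+2h$ columns. Row-by-row dynamic programming, followed by direct minimization over the jumps, therefore computes a tile product in $\Oh(n)$ time with $\Oh(\sqrt n)$ words.

There are $\Oh(KN/W)=\Oh(n)$ tiles in all layers together. Theorem~\ref{thm:monge} and Lemma~\ref{lem:path} hence give the optimum and the crossing points with $\Os(n)$ products, in $\Os(n^2)$ time and $\Os(\sqrt n)$ words. Finally, apply Theorem~\ref{thm:hirschberg} between consecutive crossing points, in order. A crossing point that is a center has only one incoming and one outgoing edge, and these are output directly. This takes $\Oh(Kh^2)$ further time. Converting words to bits does not affect the $\Os$ bounds.
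\end{proof}

\section{Longest increasing subsequence}\label{sec:lis}
Break ties between equal keys by declaring the later one smaller, which preserves the strictly increasing subsequences. Let $\rho_\alpha\in[n]$ be the position of the $\alpha$th key in sorted order. In the graph of Section~\ref{sec:grid} with $n_1=n_2=n$, \emph{mark} the centers $(\alpha-\frac12,\rho_\alpha-\frac12)$. Edges entering marked centers have weight $-1$, and all others have weight zero. The marked centers on a shortest path form an LIS. Choose
\[
s=\lceil n^{1/3}\rceil,\qquad W=s,\qquad h=s^2.
\]
Then $K=\Oh(s)$, and there are again $\Oh(n)$ tiles. The strips are now too high for plain dynamic programming, so we compute tile products with Theorem~\ref{thm:piles}.

\begin{lemma}\label{lem:lis}
Consider a tile product from $Y$ to $X$. Let $p$ be the number of marked centers inside the strip whose column is within distance $h$ of both $Y$ and $X$. For a permutation, the product can be computed in $\Oh((1+p/s)s^2\log n)$ time using $\Oh(s)$ words. For general keys, $\Oh(n\log n)$ additional time suffices.
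\end{lemma}
\begin{proof}
Below, rounding and inequalities between points are coordinatewise. A vertex $y$ reaches a vertex $z$ in a later row exactly when $\lceil y\rceil\le\lfloor z\rfloor$. Remove from $Y$ the vertices with $f(y)=+\infty$. We may assume that some vertex remains.

\textit{Targets.} The columns reachable from $y$ across the strip form an interval, and the minimum in~\eqref{eq:strip} is attained at the one nearest to $x$. This is either $x$ itself or the end of a horizontal or vertical path from $\lceil y\rceil$. Let $Z$ be the set of these $\Oh(s)$ vertices, over all $y\in Y$ and $x\in X$. It suffices to compute
\[
F(z)=\min_{y\in Y}\bigl(f(y)+\dist_i(y,z)\bigr)\qquad(z\in Z),
\]
since the product then follows in $\Oh(s^2)$ time.

The second coordinates of $Y\cup Z$ and of their roundings lie in $\Oh(1)$ ranges of length $\Oh(s)$. For general keys, we first fetch the keys whose sorted positions lie in these ranges. Bisection on the key value, followed by a scan with a heap, does this in $\Oh(n\log n)$ time with $\Oh(s)$ words. Afterwards any marked center can be compared with any of these points in constant time. For a permutation no preparation is needed.

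\textit{Nearby targets.} Let $c^-$ and $c^+$ be the coordinatewise minimum and maximum of $\lceil y\rceil$ over $y\in Y$. They differ by at most $s$ in each coordinate. Call a marked center \emph{special} if one of its coordinates lies between the corresponding coordinates of $c^-$ and $c^+$. There are at most $2s$ special centers. Those reachable from $Y$ within the strip are found by scanning $\Oh(h)$ input positions. Every other marked center entered by a path from $Y$ exceeds $c^+$ in both coordinates.

Call $z\in Z$ \emph{distant} if $\lfloor z\rfloor$ exceeds $c^+$ in both coordinates. If $z$ is not distant, all marked inner vertices of a path from $Y$ to $z$ are special. Dynamic programming over $Y$, the special centers and $Z$ gives all such values $F(z)$ in $\Oh(s^2)$ time.

\textit{Distant targets.} The end of a horizontal or vertical path from $\lceil y\rceil$ is not distant, so every distant $z$ belongs to $X$. Any $y\in Y$ reaches $z$ through $c^+$, and in doing so can collect all nonspecial marked centers of any path from $Y$ to $z$. Hence the distances from the vertices of $Y$ to $z$ differ by at most $2s$. We may thus discard every $y$ with $f(y)>\min f+2s$. For the others put $\lambda(y)=\min f+2s+1-f(y)$, which lies in $[2s+1]$.

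Consider the following set of points in the plane:
\begin{itemize}
\item for each remaining $y$, an increasing chain of $\lambda(y)$ artificial points, infinitesimally larger than $y$ in both coordinates;
\item for each distant $z$, a \emph{probe} infinitesimally smaller than $z$ in both coordinates;
\item every marked center that is larger than some artificial point and smaller than some probe.
\end{itemize}
Different artificial chains are incomparable, as are different probes. A longest increasing chain ending at the probe of $z$ thus consists of one entire artificial chain, say that of $y$, the marked inner vertices of a path from $y$ to $z$, and the probe. Its length is $\min f+2s+2-F(z)$ if $z$ is unmarked, and one less if $z$ is marked. So the ranks of the probes determine the remaining values $F(z)$.

Ordered by first coordinate, the point set is a sequence of $\Oh(s^2)$ keys with LIS length at most $p+2s+2$. To scan it, merge the artificial points and probes, generated as needed, with $\Oh(h)$ consecutive input positions. Membership of a marked center is tested by binary search, since $Y$ and $Z$ are antichains. A scan takes $\Oh(s^2\log n)$ time, and Theorem~\ref{thm:piles}(a) finds the ranks in $\Oh(1+p/s)$ scans.
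\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Theorem~\ref{thm:monge} and Lemma~\ref{lem:path} find the crossing points with $\Os(s)$ words, $\Os(n)$ products, and $\Os(n^{4/3})$ further time. A marked center lies inside at most one strip. It is within distance $h$ of $\Oh(h/W)=\Oh(s)$ tiles in the two layers bounding that strip, and every product that counts it in $p$ is charged to one of these tiles. The sum of $p$ over all products is therefore $\Os(ns)$. By Lemma~\ref{lem:lis}, the products take $\Os(ns^2)=\Os(n^{5/3})$ time for a permutation, and $\Os(n^2)$ time in general.

For consecutive crossing points $y$ and $z$, it remains to output a longest chain of marked centers between $\lceil y\rceil$ and $\lfloor z\rfloor$, followed by $z$ if it is marked. This is an LIS problem on at most $h$ consecutive positions with a restricted key range. The bounds of the range are found in $\Oh(n\log n)$ time by bisection. Read all keys outside the range as the same value $-\infty$, and prepend one more copy of that value. Apply Theorem~\ref{thm:piles}(b) and suppress the first key of its output. Each strip takes $\Oh(n\log^2n)$ time and $\Oh(s)$ words, which is within the claimed bounds.
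\end{proof}

\section{Consequences and limitations}
Theorem~\ref{thm:main}(a) also covers dynamic time warping with polynomially bounded integer costs: the cost of a vertex is placed on each edge entering it. For such costs, it covers the discrete Fr\'echet distance as well. One bisects on a threshold and gives cost one to the vertices exceeding it.

With $W=1$, Theorem~\ref{thm:monge} applies to arbitrary Monge matrices with polynomially bounded integer entries. It finds a shortest path through $K$ matrices of order $N$ with $\Os(KN)$ entry evaluations and $\Os(K)$ words. Repeated matrix searching~\cite{SMAWK} needs $\Oh(KN)$ evaluations for the path length, but stores a vector of $N$ values.

Our method has two evident restrictions. The number of sweeps depends on the bit length of the weights, so it does not handle arbitrary real costs. The hidden subpolynomial factor is also large, and we make no claim of practical efficiency.

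The exponent $1/2$ comes from balancing two costs. A cut is recorded at $\Theta(n/h)$ layers, while a tile product makes efficient use of a strip of height $h$ only when it handles about $h$ columns at once. We prove no lower bound showing that this balance is necessary. Whether LCS can be computed in $n^{2+{\rm o}(1)}$ time with $\Oh(n^{1/2-\varepsilon})$ bits remains open, as does whether the overhead in Theorem~\ref{thm:main} can be made polylogarithmic.

\end{document}
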